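\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\hx}{\hat x}
\newcommand{\li}{\mathrm{light}}
\newcommand{\Cov}{\mathrm{Cov}}

\begin{document}
\title{The exact threshold in the rainbow Dirac theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Coulson and Perarnau proved that an edge-coloured graph on $n$ vertices with minimum degree at least $n/2$ has a rainbow Hamilton cycle if no colour appears more than $\mu n$ times, for some small $\mu>0$. For every large $n$ we determine exactly how often a colour may appear. The answer is $n/8+\Theta(\sqrt n)$. This proves a conjecture of Peng and Yan for large $n$, without its assumption that the colouring is proper. We also find the asymptotically optimal bound for larger minimum degrees, and show that an $n\times n$ array in which no symbol appears more than $(1-o(1))n$ times has a transversal.
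\end{abstract}

\section{Introduction}

A \emph{transversal} of an $n\times n$ array of symbols is a set of $n$ cells, no two of which agree in row, column or symbol. Erd\H{o}s and Spencer~\cite{ES} showed that there is one if no symbol fills more than $(n-1)/16$ cells, and Bissacot, Fern\'andez, Procacci and Scoppola~\cite{BFPS} raised the constant to $27/256$. If each symbol fills $n$ cells, then there need not even be $n-1$ such cells, as Pokrovskiy and Sudakov~\cite{PS} showed, although Chakraborti, Christoph, Hunter, Montgomery and Petrov~\cite{CCHMP} proved that there are always $n-o(n)$. Kathapurkar, Morris and Perarnau~\cite{KMP} raised the possibility that a bound of $n-o(n)$ on each symbol already forces a transversal.

An array is an edge-colouring of $K_{n,n}$, and the same question can be asked about other graphs. A colouring is \emph{$b$-bounded} if every colour is used on at most $b$ edges, and a subgraph is \emph{rainbow} if its edges have distinct colours. Albert, Frieze and Reed~\cite{AFR} found a rainbow Hamilton cycle in every $(n/64)$-bounded colouring of a large complete graph $K_n$. The asymptotically optimal bound $(1/2-o(1))n$ is known when, in addition, each colour appears rarely at each vertex~\cite{KKKO,MPS}.

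A \emph{Dirac graph} is a graph on $n$ vertices with minimum degree at least $n/2$. Such graphs are Hamiltonian~\cite{Dirac}. Coulson and Perarnau~\cite{CP} proved that, for some $\mu>0$, every $\mu n$-bounded colouring of a large Dirac graph has a rainbow Hamilton cycle. Their proof uses the regularity lemma and gives no explicit $\mu$. They also showed that $\mu$ cannot exceed $1/8$. Peng and Yan~\cite{PY} proved that every proper $(n/8)$-bounded colouring of a graph with minimum degree at least $(1/2+\eps)n$ has a Hamilton cycle with $n-o(n)$ colours, and they proposed the following.

\begin{conjecture}[Peng and Yan~\cite{PY}]\label{conj}
Every proper $(n/8)$-bounded colouring of a Dirac graph on $n$ vertices contains a rainbow Hamilton cycle.
\end{conjecture}

More recent work counts the colours on a Hamilton cycle in unbounded proper colourings~\cite{CHLWY}, and obtains rainbow Hamilton cycles in sparse pseudorandom graphs, again with a small constant~\cite{AHP}.

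We determine the exact threshold for large Dirac graphs and arbitrary colourings. Let
\[
b(n)=\min\left\{\left\lceil\frac{\lceil d/2\rceil(n+d)}{4(d-1)}\right\rceil:\ 2\le d\le n-2,\ d\equiv n \pmod 2\right\}.
\]
The fraction equals $\frac18\big(n+d+1+\frac{n+1}{d-1}\big)$ for even $n$ and $\frac18\big(n+d+2+\frac{2n+2}{d-1}\big)$ for odd $n$. Hence $b(n)=n/8+\sqrt n/4+O(1)$ for even $n$, and $b(n)=n/8+\sqrt{2n}/4+O(1)$ for odd $n$.

\begin{theorem}\label{thm:main}
There is $n_0$ such that, for $n\ge n_0$, every $(b(n)-1)$-bounded colouring of a Dirac graph on $n$ vertices contains a rainbow Hamilton cycle.
\end{theorem}

In particular, Conjecture~\ref{conj} holds for large $n$, even for colourings that are not proper. The construction of Coulson and Perarnau, with its parameter optimised, shows that Theorem~\ref{thm:main} is best possible.

\begin{theorem}\label{thm:sharp}
For every $n\ge4$, some Dirac graph on $n$ vertices has a $b(n)$-bounded colouring with no rainbow Hamilton cycle.
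\end{theorem}

For larger minimum degrees we find the threshold asymptotically.

\begin{theorem}\label{thm:alpha}
Let $1/2<\alpha<1$ and $\eps>0$, let $\mu(\alpha)=(\alpha+\sqrt{2\alpha-1})/4$, and let $n$ be sufficiently large. Every $(\mu(\alpha)-\eps)n$-bounded colouring of a graph on $n$ vertices with minimum degree at least $\alpha n$ contains a rainbow Hamilton cycle. This is false with $\mu(\alpha)+\eps$ in place of $\mu(\alpha)-\eps$.
\end{theorem}

The quantity $2\mu(\alpha)n$ is, asymptotically, the largest degree of a regular spanning subgraph that such a graph must contain; see~\cite{CKO}.

The proofs rest on a rounding theorem (Theorem~\ref{thm:round}). It says that a fractional perfect matching of a dense expander in which every colour has weight at most $1-\eps$ can be turned into a rainbow Hamilton cycle. We first match large monochromatic stars to their colours, in a random way with little dependence. This idea comes from~\cite{CCHMP}, where a vanishing proportion of the vertices may be lost. Here no vertex may be lost, and we build the matching differently, using the moves of dependent rounding~\cite{GKPS} guided by concave potentials as in~\cite{HO}. We then split the graph into small random blocks and choose a perfect matching in one block after another. The unused colours are tracked by a rescaled martingale, as in the online edge-colouring algorithm of Blikstad, Svensson, Vintan and Wajc~\cite{BSVW}.

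As in~\cite{CP}, Dirac graphs that resemble two cliques or a complete bipartite graph are treated separately. For these we fix a small rainbow linear forest by an exact count, and extend it with the rounding theorem.

The method also answers the two questions with which we began. Both constants below are optimal, since $n$ colours are needed.

\begin{corollary}\label{cor}
Let $\eps>0$ and let $n$ be sufficiently large. Every $(1/2-\eps)n$-bounded colouring of $K_n$ contains a rainbow Hamilton cycle. Every $n\times n$ array in which no symbol appears more than $(1-\eps)n$ times has a transversal.
\end{corollary}

We write $c(e)$ for the colour of an edge $e$. For vertex sets $S$ and $T$, we let $e(S,T)$ count the ordered pairs $(u,v)\in S\times T$ of adjacent vertices, and $\partial S$ is the set of edges with exactly one end in $S$. Given edge weights $x$, we write $x(E)$, $x(v)$ and $x(c)$ for the total weight of a set $E$ of edges, of the edges at a vertex $v$, and of the edges of colour $c$. We put $t_+=\max\{t,0\}$. The notation $\alpha\ll\beta$ means that $\alpha$ is sufficiently small in terms of $\beta$. Logarithms are natural.

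\section{A trichotomy for Dirac graphs}

Let $G$ be a graph on $n$ vertices. We say that $G$ is
\begin{itemize}
\item[-] \emph{$\gamma$-close to $2K_{n/2}$} if there are disjoint non-empty sets $A_0,B_0$ such that $G[A_0]\cup G[B_0]$ has minimum degree at least $(1/2-\gamma)n$;
\item[-] \emph{$\gamma$-close to $K_{n/2,n/2}$} if the same holds for $G[A_0,B_0]$;
\item[-] \emph{$\nu$-mixing} if $e(S,T)\ge\nu n^2$ whenever $|S|,|T|=(1/2\pm\nu)n$.
\end{itemize}
In the first two cases $|A_0|,|B_0|=(1/2\pm\gamma)n$. The next lemma is a variant of the classification of K\"uhn, Lapinskas and Osthus~\cite{KLO}.

\begin{lemma}\label{lem:tri}
Suppose $1/n\ll\nu\ll\gamma\ll1$. Every Dirac graph $G$ on $n$ vertices is $\nu$-mixing, $\gamma$-close to $2K_{n/2}$, or $\gamma$-close to $K_{n/2,n/2}$.
\end{lemma}
\begin{proof}
Let $S,T$ show that $G$ is not $\nu$-mixing, and put $I=S\cap T$ and $V=V(G)$. At most $|I|+2\nu n$ vertices lie outside $S\cup T$, so
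\[
|I|(n/2-|I|-2\nu n)\le e(I,S\cup T)\le2\nu n^2 .
\]
Thus $|I|=O(\nu)n$ or $|I|\ge(1/2-O(\nu))n$. In the first case $e(S,V\sm S)=O(\nu)n^2$, so by the degree condition only $O(\nu)n^2$ pairs are missing inside $S$ and inside $V\sm S$. In the second case $e(S,S)=O(\nu)n^2$, so only $O(\nu)n^2$ pairs are missing between $S$ and $V\sm S$. To obtain $A_0$ and $B_0$, delete from $S$ and $V\sm S$ the $O(\sqrt\nu)n$ vertices that lie in more than $\sqrt\nu n$ missing pairs.
\end{proof}

\section{A Rounding Theorem}

We state the theorem for bipartite graphs. In applications, the two parts consist of the last and the first vertices of some paths, and $J$ records which ends belong together.

\begin{theorem}\label{thm:round}
Suppose $1/n\ll\delta\ll\eps,\lambda,1/L\le1$. Let $H$ be a bipartite graph with parts $X,Y$ of size $n$ and an $Ln$-bounded colouring. Suppose that $H$ is the vertex-disjoint union of one or two \emph{pieces} $H_j$, where $H_j$ has $n_j\ge n/L$ vertices in each part. Let $x:E(H)\to[0,L/n]$ satisfy
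\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} $x(v)=1\pm\delta$ for every vertex $v$;
\item\label{W2} $x(\partial U)\ge\lambda|U|$ whenever $U\subseteq V(H_j)$ and $|U|\le n_j$;
\item\label{W3} $x(c)\le1-\eps$ for every colour $c$.
\end{enumerate}
Let $J$ be any perfect matching between $X$ and $Y$, not necessarily contained in $H$. If there are two pieces, assume that some pair of $J$ meets both. Then $H$ has a rainbow perfect matching $M$ such that $M\cup J$ is a single cycle.
\end{theorem}

Throughout this section,
\[
\eta=\eps/10,\qquad \ell=\log n,\qquad\theta=\ell^{-5},\qquad m=\lceil n^{1/100}\rceil,\qquad R=200,
\]
and $\rho$ is a constant with $\delta\ll\rho\ll\eps,\lambda,1/L$. The letter $K$ denotes a constant that depends only on $\eps,\lambda,L$ and may change from line to line. An event holds \emph{with high probability} if it fails with probability $n^{-\omega(1)}$.

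We use the inequalities of Hoeffding and McDiarmid~\cite{McD}, and that of Freedman~\cite{Fre}. The last says that a martingale with increments at most $a$ in absolute value, and with total conditional variance at most $v$, deviates from its initial value by more than $t$ with probability at most $2\exp(-t^2/(2v+2at/3))$.

A digraph on $k$ vertices is a \emph{robust $(\nu,\tau)$-outexpander} if, for every set $A$ with $\tau k\le|A|\le(1-\tau)k$, at least $|A|+\nu k$ vertices have at least $\nu k$ in-neighbours in $A$.

\begin{theorem}[Lo and Patel~\cite{LP}]\label{thm:LP}
Suppose $4(\log^2k/k)^{1/13}<\nu\le\tau\le\gamma/16<1/16$. Every robust $(\nu,\tau)$-outexpander on $k$ vertices with all in- and out-degrees at least $\gamma k$ has a directed Hamilton cycle.
\end{theorem}

\subsection{Matching stars to colours}

Put $h=\lceil10\ell/\eta\rceil$ and $D=4h$. We call the vertices of the auxiliary graphs in this subsection \emph{nodes}.

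\begin{lemma}\label{lem:forest}
Let $T_0$ be a bipartite graph with parts $P,Q$, where $|P|\le2n$ and $|Q|\le n^2$. Let $y_0$ be non-negative edge weights with $y_0(s)\le1$ at every node $s$. Let $\cA$ be a set of at most $2n$ vectors in $[0,n^{-0.9}]^{E(T_0)}$. Then there are non-negative edge weights $y$ such that
\begin{enumerate}[label=(\roman*)]
\item $y(u)=y_0(u)$ for $u\in P$, and $y(c)\le y_0(c)+\eta$ for $c\in Q$;
\item the support of $y$ is a forest with no path of length $D$;
\item $|\alpha\cdot(y-y_0)|\le n^{-1/4}$ for every $\alpha\in\cA$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $y=y_0$. Call $c\in Q$ \emph{tight} if $y(c)=y_0(c)+\eta$. A \emph{move} adds $\zeta$ and $-\zeta$ alternately to at most $D$ edges of the support, which form a cycle or a path between two non-tight nodes of $Q$. The values of $\zeta$ that preserve (i) and $y\ge0$ form an interval around $0$, and we always take one of its ends. Each move then removes an edge from the support or makes a node tight, and neither change is ever undone. If a function of $y$ is concave in $\zeta$, we can choose the end so that it does not increase.

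Let $t=n^{1/3}$. For $\alpha\in\cA\cup(-\cA)$ put
\[
g_\alpha(y)=t\,\alpha\cdot(y-y_0)-2Dt^2\sum_e\alpha_e^2y_e^2 .
\]
Along a move with edge set $E$ we have $g_\alpha'=t\sum_{e\in E}\pm\alpha_e(1-4Dt\alpha_ey_e)$ and $g_\alpha''=-4Dt^2\sum_{e\in E}\alpha_e^2$. Since $Dt|\alpha_e|=o(1)$, the Cauchy--Schwarz inequality gives $(g_\alpha')^2+g_\alpha''\le0$. So $\Psi=\frac1{8n}\sum_\alpha e^{g_\alpha}$ is concave along moves. Initially $\Psi\le1/2$.

First make moves on cycles, without increasing $\Psi$, until the support has no cycle of length at most $D$. This does not change any $y(c)$. The support now has at most $n^4$ paths that start and end in $Q$ and contain exactly $h$ nodes of $Q$, because the ends determine the path. For each such path, add to $\Psi$ the product of $y(c)/(y_0(c)+\eta)$ over these $h$ nodes. Each product is at most $(1+\eta)^{-h}\le n^{-5}$, so now $\Psi<1$. A move on a path changes just two values $y(c)$, in opposite directions, so the products are concave along it. Make moves on paths, without increasing $\Psi$, for as long as possible.

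At the end $\Psi<1$, so every path in the support with $h$ nodes of $Q$ has a non-tight one. A path of length $D$ would therefore contain two non-tight nodes and allow another move. So there is no such path, and hence no cycle. Finally $g_\alpha\le\log(8n)$ and $2Dt^2\sum_e\alpha_e^2y_e^2\le4Dt^2n^{-0.8}\le1$, which gives (iii).
\end{proof}

\begin{lemma}\label{lem:tree}
Let $T$ be a forest with no path of length $D$, and with edge weights $y_e\in(0,1)$ such that $y(s)\le1$ at every node. There is a random matching $M^*$ of $T$, determined by independent \emph{pointers}, one for each node, such that
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} $\bP(e\in M^*)=y_e$ for every edge $e$;
\item\label{T2} $\bP(uc\in M^*,\ c'\text{ is unmatched})\ge y_{uc}(1-y(c'))$ for distinct edges $uc,uc'$;
\item\label{T3} whether a given node or edge is used by $M^*$ depends on at most $D$ pointers, and changing one pointer alters this for at most $4D$ nodes and edges.
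\end{enumerate}
\end{lemma}
\begin{proof}
Root each component. A node $s$ with parent edge $e$ points to each child edge $f$ with probability $y_f/(1-y_e)$, and otherwise points nowhere. At a root, read $y_e=0$. Working downwards, put $f$ in $M^*$ if $s$ points to $f$ and $e\notin M^*$. Then \ref{T1} follows by induction. The probability in \ref{T2} equals $y_{uc}(1-y(c'))/(1-y_{uc'})$, both when $c'$ is a child of $u$ and when it is the parent of $u$. The status of a node or edge depends only on the pointers along its path to the root. Changing the pointer at $s$ changes $M^*$ only along two paths descending from $s$. This gives \ref{T3}.
\end{proof}

We now apply these lemmas to $H$. As long as there are a vertex $u$ and a colour $c$ for which the unassigned edges of colour $c$ at $u$ have weight at least $\theta$, assign all these edges to a new \emph{heavy star} with centre $u$. We say that $u$ \emph{owns} them and that their other ends are \emph{leaves}. The edges never assigned are \emph{light}. Each vertex is the centre of at most $2/\theta$ heavy stars, and each colour has at most $1/\theta$ heavy stars. The light edges of one colour at one vertex have weight less than $\theta$. We write $x_\li(c)$ for the weight of all light edges of colour $c$.

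Let $p_u$ be the weight of the edges owned by $u$, and let $s_u=\max\{p_u,1-\eta\}$. Call $u$ \emph{full} if $p_u\ge1-\eta$. Form a bipartite graph $T_0$ between $V(H)$ and the colours, in which each heavy star $S$ is an edge joining its centre $u$ to its colour. Give it weight $y_0(S)=x(S)/s_u\ge\theta/2$. Then $y_0(u)=p_u/s_u\le1$ and $y_0(c)\le x(c)-x_\li(c)+2\eta\le1$. For each vertex $v$, define a vector whose $S$-coordinate is $x_e/y_0(S)$ if $v$ is the leaf of some $e\in S$, and is $0$ otherwise. Apply Lemma~\ref{lem:forest} with these vectors to get $y$. Then
\begin{equation}\label{eq:slack}
y(c)+x_\li(c)\le1-7\eta\qquad\text{for every colour }c.
\end{equation}
Put $x'_e=x_ey(S)/y_0(S)$ for $e$ in a heavy star $S$, and $x'_e=x_e$ for light $e$. The weights $x'$ and $x$ give the same total to the edges owned by a vertex. They give the same total, up to $n^{-1/4}$, to the edges of which a vertex is the leaf. Also $x'_e\le K/(\theta n)$ and $x'(c)\le2$.

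Let $M^*$ be the random matching given by Lemma~\ref{lem:tree} for the support of $y$. For heavy stars $S$, colours $c$ and vertices $u$, define
\[
f_S=\frac{\one[S\in M^*]}{y_0(S)},\qquad
f_c=\frac{\one[c\text{ unmatched}]}{1-y(c)},\qquad
f_u=\frac{1-(1-\eta)\one[u\text{ matched}]}{1-p_u},
\]
except that $f_u=1$ if $u$ is full. Full vertices are always matched. We have $\bE f_S=y(S)/y_0(S)$ and $\bE f_c=\bE f_u=1$, as well as $f_c\le1/\eta$ and $\eta\le f_u\le1/\eta$. For a light edge $e=uv$ of colour $c$, put
\[
N_e=\bE[f_uf_vf_c]\in[\eta^2,\eta^{-2}].
\]

\subsection{Random blocks}

Independently of $M^*$, split each piece uniformly at random into \emph{blocks} of prescribed sizes. A block $B$ has $m_B$ vertices in each of $X$ and $Y$. Each piece has one \emph{final} block, with $m_B=m^3$. The other blocks are \emph{ordinary} and have $m\le m_B\le2m$. For an edge $e$ inside a block $B$ of $H_j$, put $\hx_e=x_en_j/m_B$ and $\hx'_e=x'_en_j/m_B$. All other edges are discarded.

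\begin{lemma}\label{lem:blocks}
There is $\lambda_1=\lambda_1(\lambda,L)>0$ such that the following hold with probability at least $1-n^{-10}$.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} For every vertex $u$, we have $\hx(E)=x(E)\pm m^{-1/3}$ and $\hx'(E)=x'(E)\pm m^{-1/3}$ whenever $E$ is a heavy star centred at $u$, the set of edges with leaf $u$, the set of light edges at $u$, or the set of light edges of one colour at $u$.
\item\label{P2} $\hx(\partial U)\ge\lambda_1|U|$ for every block $B$ and every $U\subseteq B$ with $|U|\le m_B$.
\item\label{P3} $\hx_\li(c)\le x_\li(c)+\eta/2$ and $\hx(c)+\hx'(c)\le4$ for every colour $c$.
\item\label{P4} In every block $B$, the edges of any one colour can be covered by $R$ vertices. For every other block $B'$, so can the edges of $B$ whose colours appear in $B'$.
\end{enumerate}
\end{lemma}
\begin{proof}
In \ref{P1}, each quantity is an average of at least $m$ numbers in $[0,K/\theta]$ sampled without replacement. So Hoeffding's inequality applies.

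For \ref{P2}, let the weight of a walk be the product of its edge weights. We claim that there are $k,\kappa>0$, depending only on $\lambda$ and $L$, such that any two vertices $u,v$ of a piece are joined by walks of length at most $k$ with total weight at least $\kappa/n$. Fix $u$. The set $U_1=\{v:x_{uv}\ge1/(4n)\}$ has size at least $n/(2L)$. If at least $n/(4L)$ vertices of the piece lie outside $U_i$, then by \ref{W2} at least $\lambda n/(16L)$ of them send weight at least $\lambda/(16L)$ to $U_i$. Add these to form $U_{i+1}$. After a bounded number of steps fewer than $n/(4L)$ vertices remain outside. Then every vertex of the piece sends weight at least $1/2$ to $U_i$, and the claim follows.

For $u\ne v$, walks that repeat a vertex contribute only $O(n^{-2})$. So, given that $u,v\in B$, the paths of length at most $k$ from $u$ to $v$ in $B$ have expected total $\hx$-weight at least $\kappa/(2Lm_B)$. Replacing one other vertex of $B$ changes this total by $O(m_B^{-2})$. By the bounded differences inequality for random subsets, with high probability the total is at least $\kappa/(4Lm_B)$ for all $u,v$ and $B$. Sum over $u\in U$ and $v\in B\sm U$. Every path counted uses an edge $e\in\partial U$. By \ref{P1} we have $\hx(w)\le2$ at every vertex $w$, so the paths of length at most $k$ through $e$ have total weight at most $2k^22^k\hx_e$. This proves \ref{P2}.

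For \ref{P3}, let $k=\lceil\ell^2\rceil$ and let $E$ be a set of edges with $x(E)\le1$. Condition on the blocks of any $2k$ vertices. The edges among these vertices contribute at most $4k^2K/(\theta m)=o(1)$ to $\hx(E)$. Every other edge $e$ contributes at most $(1+o(1))x_e$ in expectation. Expanding $\hx(E)^k$ one factor at a time gives $\bE\,\hx(E)^k\le(x(E)+o(1))^k$. By Markov's inequality, $\hx(E)\le x(E)+\eta/2$ with high probability. The same argument applies to $\hx'$.

In \ref{P4}, the edges in question come from a set of at most $n^{1.1}$ edges, which is fixed once $B'$ is given. The probability that $B$ contains a matching of $100$ of them is at most $n^{110}(Km^3/n)^{200}\le n^{-50}$. Take a union bound, and use the vertices of a maximal matching as the cover.
\end{proof}

\subsection{The process}\label{sec:process}

Give each colour an independent \emph{label}, which is $1$ or $2$ with probability $\eta$ each, and is $0$ otherwise. For $j\in\{0,1,2\}$ put
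\[
w^j(c)=f_c\,\frac{\one[c\text{ has label }j]}{\bP(c\text{ has label }j)} .
\]
For each block $B$ and colour $c$, split the edges of colour $c$ in $B$ into $R$ stars, some of which may be empty. \emph{Select} one of them uniformly and independently. Put $G_e=R$ if $e$ lies in a selected star, and $G_e=0$ otherwise.

We visit the ordinary blocks in a fixed order and choose a perfect matching in each. We maintain colour weights $w$, starting from $w=w^0$. For an edge $e$ of an ordinary block, let $W_e=G_ew(c(e))$, with $w$ as it is when that block is reached. For an edge of the final block of $H_j$, let $W_e=G_ew^j(c(e))$. In every block define
\[
z_e=\begin{cases}\hx_ef_uf_vW_e/N_e&\text{if }e=uv\text{ is light},\\
\hx_ef_Sf_v&\text{if }e\text{ lies in the heavy star }S\text{ and has leaf }v,\end{cases}
\qquad a_e=(\hx_e+\hx'_e)W_e .
\]
An edge is \emph{usable} if $z_e+a_e>0$. The usable edges of one colour in a block form a star: they lie in a star of $M^*$ if the colour is matched, and in the selected star otherwise.

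When we reach an ordinary block $B$, the pairs of $J$ and the edges chosen so far will form disjoint paths. Call such a path \emph{internal} if both its ends lie in $B$, and \emph{forbid} every edge between two ends of internal paths. Take a fractional perfect matching $z^*$ of $B$ that vanishes on the forbidden edges and satisfies
\begin{equation}\label{eq:cap}
z^*\le(1+\rho)z+\rho a .
\end{equation}
By Birkhoff's theorem, there is a random perfect matching of $B$ that contains each edge $e$ with probability $z^*_e$. Choose one in this way. For each colour $c$ with $w(c)>0$, the probability that $c$ is used is $\pi(c)=z^*(c)$. Set $w(c)$ to $0$ if $c$ is used, and divide it by $1-\pi(c)$ otherwise.

If the splitting into stars is impossible in $B$, or if $z^*$ does not exist, the process \emph{stops} and $w$ keeps its value from then on. All choices in $B$ are made by fixed rules that do not look at the blocks not yet visited.

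No cycle is created, since it would consist of internal paths and forbidden edges. The chosen edges are rainbow, and they remain so if we add any matchings of usable edges in the final blocks.

For an ordinary block $B$ and a colour $c$, put
\[
q_B(c)=\sum_{\substack{e=uv\in B\\c(e)=c}}G_e\Big((1+\rho)\one[e\text{ light}]\frac{\hx_ef_uf_v}{N_e}+\rho(\hx_e+\hx'_e)\Big).
\]
Then $\pi(c)\le w(c)q_B(c)$. So, while $w(c)>0$, the step in $B$ lowers $1/w(c)$ by at most $q_B(c)$. By \eqref{eq:slack}, $1/w(c)$ starts at $x_\li(c)+5\eta$ or more. We shall show that, with high probability,
\begin{equation}\label{eq:budget}
\sum_Bq_B(c)\le x_\li(c)+3\eta\qquad\text{for every colour }c.
\end{equation}
Given \eqref{eq:budget}, we always have $w(c)/(1-\pi(c))\le1/(2\eta)$, and each $w(c)$ is a martingale.

\subsection{Concentration}

In this subsection we condition on blocks that satisfy \ref{P1}--\ref{P4}, and we regard all selections as made in advance. The \emph{initial variables} are the $f_u$, the $f_c$, the indicators $\one[S\in M^*]$, the labels and the selections. Let $W_e^0$ be defined like $W_e$, but with $w^0$ in place of $w$ in the ordinary blocks. Then $\bE W^0_e=1$.

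Consider $\Phi=\sum_i\alpha_iY_i$, where the $\alpha_i\ge0$ are fixed and each $Y_i\in[0,K]$ is a function of at most five initial variables. We call $\Phi$ a \emph{$(\mu,\tau)$-sum} if $\sum_i\alpha_i\le\mu$ and, for each initial variable, the terms that involve it have coefficients summing to at most $\tau$.

\begin{lemma}\label{lem:conc}
Let $\Phi$ be a $(\mu,\tau)$-sum and let $0<t\le\mu$.
\begin{enumerate}[label=(\alph*)]
\item $\bP(|\Phi-\bE\Phi|>t)\le2\exp(-t^2/(K\ell^2\mu\tau))$.
\item If $f$ is one of the variables $f_u$ or $f_c$, then $\sum_i\alpha_i|\Cov(f,Y_i)|\le K\ell^2\tau$.
\item Suppose that $Y_i=Y_i'W^0_{e_i}$, where $Y'_i\in[0,K]$ and all the $e_i$ lie in one block $B$. Let $\Phi'=\sum_i\alpha_iY'_iW_{e_i}$. Given any values of the initial variables that satisfy \eqref{eq:budget}, we have $\bP(|\Phi'-\Phi|>t)\le2\exp(-t^2/(K\mu\tau))$.
\end{enumerate}
\end{lemma}
\begin{proof}
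The pointers, labels and selections are independent inputs. By \ref{T3}, changing one input changes $\Phi$ by at most $K\ell\tau$. Each term depends on at most $K\ell$ inputs, so the largest possible changes sum, over all inputs, to at most $K\ell\mu$. Their squares therefore sum to at most $K\ell^2\mu\tau$, and (a) follows from McDiarmid's inequality.

The sum in (b) equals $\Cov(f,\tilde\Phi)$, where $\tilde\Phi=\sum_i\pm\alpha_iY_i$ with suitable signs. The variable $f\le K$ is determined by at most $D$ pointers. The conditional expectation of $\tilde\Phi$ given these pointers varies by at most $D\cdot K\ell\tau$. This gives (b).

In (c) we may assume that $B$ is ordinary. Then $\Phi$ and $\Phi'$ are the initial value and the value on reaching $B$ of a martingale $\sum_c\beta_cw(c)$. Here $0\le\beta_c\le K\tau$ and $\sum_c\beta_c\le K\mu$, and $\beta_c=0$ unless $c$ appears in $B$. By \ref{P4}, the step in an earlier block $B'$ uses at most $R$ colours that appear in $B$. The increment at that step is $\bE\xi-\xi$, where
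\[
\xi=\sum_c\frac{\beta_cw(c)}{1-\pi(c)}\one[c\text{ is used}]\in[0,K\tau]
\]
and the expectation is conditional on the past. Its conditional variance is at most $K\tau\,\bE\xi\le K\tau\sum_c\beta_cq_{B'}(c)$. By \eqref{eq:budget}, the total conditional variance is at most $K\tau\mu$. Now apply Freedman's inequality.
\end{proof}

Put $g_e=\hx_e$ for light $e$, and $g_e=\hx_ef_S$ for $e$ in a heavy star $S$. We define two \emph{triples} $(\phi,\psi,\psi')$ of functions on the ordered pairs $(u,v)$ of adjacent vertices in a block. All values not specified are zero.
\begin{itemize}
\item[-] \emph{First triple.} Let $\phi(u,v)=g_{uv}$ if $u$ is full and owns $uv$, or if $u$ is not full and does not own $uv$. If $u$ owns $uv$, let $\psi(u,v)=\hx'_{uv}$ and $\psi'(u,v)=\hx'_{uv}W_{uv}+g_{uv}$.
\item[-] \emph{Second triple.} Let $\phi(u,v)=\hx'_{uv}$. If $u$ owns $uv$, let $\psi(u,v)=\hx_{uv}$ and $\psi'(u,v)=\hx_{uv}W_{uv}$.
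\end{itemize}

\begin{lemma}\label{lem:est}
With high probability, \eqref{eq:budget} holds and every block $B$ has the following properties.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} Each of $z(u)$, $\hx(u)$ and $\hx'(u)$ is $1\pm K\delta$, for every $u\in B$.
\item\label{E2} If $U\subseteq B$ and $E$ is the set of light edges of $B$ in $\partial U$, then $\hx(E)\le\sum_{e\in E}\hx_eW_e+\delta|U|$.
\item\label{E3} For both triples and every $u\in B$, the sums of $\phi(u,v)$, $\psi(u,v)$ and $\psi'(u,v)$ over $v$ are at most $K$, and the first is at least $\eta/2$.
\item\label{E4} For both triples and all $v,v'\in B$ in the same part,
\[
\sum_u\phi(u,v)\psi(u,v')\le\sum_u\phi(u,v)\psi'(u,v')+\delta/m_B .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By \ref{P1} and \ref{P4}, the light edges of one colour have $\hx$-weight at most $2\theta$ at each vertex and at most $2R\theta$ in each block. Recall that $\ell^2\theta=\ell^{-3}$.

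Fix a colour $c$. The sum of $(\hx_e/N_e)f_uf_vG_e$ over the light edges $e=uv$ of colour $c$ in the ordinary blocks is a $(K,K\theta)$-sum. Since $N_e-\bE[f_uf_vG_e]=\Cov(f_c,f_uf_vG_e)$, Lemma~\ref{lem:conc}(b) shows that its mean is at most $\hx_\li(c)+o(1)$. By Lemma~\ref{lem:conc}(a) and \ref{P3}, with high probability the sum is at most $x_\li(c)+\eta$. The remaining terms of $\sum_Bq_B(c)$ total at most $\rho+4R\rho$. This proves \eqref{eq:budget}. From now on, for sums that contain $W_e$, we combine parts (a) and (c) of Lemma~\ref{lem:conc}.

For \ref{E1}, the claims about $\hx$ and $\hx'$ follow from \ref{P1}. For $z(u)$ we use three estimates, each of which holds with high probability.
\begin{itemize}
\item[-] For a heavy star $S$ centred at $u$, the sum $\sum_{uv\in S}\hx_{uv}f_v$ is a $(K,K/m)$-sum with mean $\hx(S)$. So it equals $(1+o(1))x(S)$.
\item[-] The sum of $g_e$ over the edges with leaf $u$ is a $(K/\theta,K/(\theta m))$-sum, whose mean is the $\hx'$-weight of these edges. So it is within $o(1)$ of their $x$-weight.
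\item[-] The sum of $(\hx_e/N_e)f_vW^0_e$ over the light edges $e=uv$ at $u$ is a $(K,K\theta)$-sum. As $N_e-\bE[f_vW^0_e]=\Cov(f_u,f_vW^0_e)$, its mean is within $o(1)$ of the $x$-weight of these edges. So the same sum with $W_e$ is within $\delta$ of that weight.
\end{itemize}
Together these give
\[
z(u)=(1+o(1))s_u\one[u\text{ matched}]+f_u\,(1-p_u\pm3\delta)=1\pm K\delta .
\]
The second estimate also shows that the edges at $u$ not owned by $u$ have $g$-weight $1-p_u\pm2\delta$. The edges owned by $u$ have $g$-weight $(1+o(1))s_u\one[u\text{ matched}]$. As $W_e\le K$, this gives \ref{E3}.

In \ref{E2}, $\sum_{e\in E}\hx_eW^0_e$ is a $(2|U|,K\theta)$-sum with mean $\hx(E)$. The failure probability is at most $4\exp(-\delta^2\ell^3|U|/K)$, which allows a union bound over all $U$.

It remains to prove \ref{E4}. Each sum over $u$ used below is an $(m_B^{-1+o(1)},m_B^{-2+o(1)})$-sum, once $W_e$ is replaced by $W^0_e$, because a colour has at most $1/\theta$ heavy stars. So, with high probability, each is within $m_B^{-4/3}$ of the mean computed with $W_e^0$. Only those $u$ that own $uv'$ contribute. For the second triple the two sides have equal means, and we are done.

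For the first triple, consider first the vertices $u$ that are not full. Split them into at most $2/\theta+1$ classes, according to whether $uv$ is light or lies in a given heavy star $S$ centred at $v$. In each class,
\[
\sum_u\hx_{uv}\hx'_{uv'}W_{uv'}\ge\sum_u\hx_{uv}\hx'_{uv'}-m_B^{-4/3}.
\]
Multiply by $1$ or by $f_S\le2/\theta$, as appropriate, and add. The total error is $o(1/m_B)$.

Now let $u$ be full, with $uv\in S$ and $uv'\in S'$ for heavy stars $S,S'$ centred at $u$. Its term on the left of \ref{E4} has mean $\hx'_{uv}\hx'_{uv'}$. If $S\ne S'$, then by \ref{T2}
\[
\bE[g_{uv}\hx'_{uv'}W^0_{uv'}]=\hx_{uv}\hx'_{uv'}\bE[f_Sf_{c(uv')}]\ge\hx'_{uv}\hx'_{uv'} .
\]
If $S=S'$, then $\bE[g_{uv}g_{uv'}]=\hx_{uv}\hx_{uv'}y(S)/y_0(S)^2\ge\hx'_{uv}\hx'_{uv'}$. So the full vertices contribute at least as much in mean to the right as to the left, and \ref{E4} follows.
\end{proof}

\subsection{Cuts in a block}

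Fix a block $B$ that satisfies \ref{P2} and \ref{E1}--\ref{E4}. For $T\subseteq B$, put
\[
U=(T\cap X)\cup((B\sm T)\cap Y),\qquad\sigma=\min\{|U|,2m_B-|U|\},\qquad d=|T|-m_B .
\]
For weights $\omega$ on edges or on ordered pairs, let $\omega^+$ be the total weight inside $T$, and let $\omega^-$ be the total weight inside $B\sm T$. For edge weights, $\omega^++\omega^-=\omega(\partial U)$. Subtract the sum of the degrees in $U\cap Y$ from the sum in $U\cap X$, and do the same for $B\sm U$. By \ref{E1}, this gives
\begin{equation}\label{eq:bal}
\omega^+-\omega^-=d\pm K\delta\sigma\qquad\text{for }\omega\in\{z,\hx,\hx'\}.
\end{equation}

\begin{lemma}\label{lem:cut}
There is $\lambda_2=\lambda_2(\eps,\lambda,L)>0$ such that $z^++z^-+a^+\ge\lambda_2\sigma$ for every $T\subseteq B$.
\end{lemma}
\begin{proof}
Call a quantity \emph{small} if it is at most $K(z^++z^-+a^++\delta\sigma)$. By \eqref{eq:bal} for $z$, the number $|d|$ is small. Hence, for $\omega\in\{\hx,\hx'\}$, if $\omega^+$ is small then so is $\omega^-$. On heavy edges $g_e\le z_e/\eta$, and on light edges $\hx_eW_e\le z_e/\eta^4$. By \ref{E2}, applied to the smaller of $U$ and $B\sm U$, both $g^+$ and $g^-$ are small.

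We claim that each triple satisfies
\begin{equation}\label{eq:transfer}
\psi^+\le K(\phi^++\phi^-+(\psi')^++\delta\sigma).
\end{equation}
By \ref{E3}, $(\eta/2)\psi^+\le\sum_{u,v'\in T}\sum_v\phi(u,v)\psi(u,v')$. The terms with $v\in T$ total at most $K\phi^+$. There are at most $m_B\sigma$ pairs $v\notin T$, $v'\in T$ in the same part. So, by \ref{E4}, the other terms total at most
\[
\delta\sigma+\sum_{v\notin T,\,v'\in T}\ \sum_{u\in B}\phi(u,v)\psi'(u,v').
\]
Here the vertices $u\in T$ contribute at most $K(\psi')^+$, and the vertices $u\notin T$ contribute at most $K\phi^-$. This proves \eqref{eq:transfer}.

In the first triple, $\phi^\pm\le2g^\pm$ and $(\psi')^+\le a^++g^+$. So $\psi^+$, the $\hx'$-weight of the heavy edges inside $T$, is small. The light edges are accounted for by $g^+$. Thus $(\hx')^+$ is small, and therefore so is $(\hx')^-$. Now the right side of \eqref{eq:transfer} is small for the second triple as well. In the same way we deduce that $\hx^+$ and $\hx^-$ are small. By \ref{P2}, $\lambda_1\sigma$ is small. The lemma follows since $\delta\ll\eps,\lambda,1/L$.
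\end{proof}

\subsection{Proof of Theorem~\ref{thm:round}}

We first bound the number of internal paths, without conditioning on the blocks. Given the history of the process, the next ordinary block is chosen uniformly from the unvisited vertices of its piece. These number $N\ge m^3$ in each part, and at most $N$ paths have both ends among them. The probability of at least $k=\lceil\ell\rceil$ internal paths is thus at most $N^k(2m/N)^{2k}\le(4/m)^k$.

If there are two pieces, fix a pair of $J$ that meets both. With probability at least $n^{-2}$, both its vertices lie in final blocks. Fix an outcome in which this happens, the conclusions of Lemmas~\ref{lem:blocks} and~\ref{lem:est} hold, and no visited block has more than $\ell$ internal paths.

We claim that the process does not stop. By \ref{P4}, the splitting into stars is always possible. Let $B$ be an ordinary block and put $\omega=(1+\rho)z+\rho a$. By \eqref{eq:bal} and Lemma~\ref{lem:cut}, every $T\subseteq B$ satisfies
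\[
\omega^+\ge d+z^--K\delta\sigma+\rho(z^++a^+)\ge d+(\rho\lambda_2-K\delta)\sigma\ge d+\delta\sigma .
\]
The forbidden edges have total $\omega$-weight at most $K\ell^2/(\theta m)=o(1)$, and $d=0$ if $\sigma=0$. So $\omega^+\ge|T|-m_B$ for all $T$, even after the forbidden edges are deleted. By the max-flow min-cut theorem, this is the condition for $z^*$ in \eqref{eq:cap} to exist.

Now let $B$ be a final block and put $k=m_B$. We claim that, for any perfect matching $J_B$ between the two parts of $B$, some perfect matching of usable edges forms a single cycle with $J_B$. Direct the usable edges from $X$ to $Y$, contract the pairs of $J_B$ and delete loops. We need a directed Hamilton cycle in the resulting digraph. We apply Theorem~\ref{thm:LP} with $\gamma=\theta^2$, $\tau=\theta^3$ and $\nu=\theta^5$.

Since $z_e+a_e\le K/(\theta k)$, property \ref{E1} shows that all in- and out-degrees are at least $\gamma k$. Let $A\subseteq B\cap X$ with $\tau k\le|A|\le(1-\tau)k$. Let $A'$ be the set of vertices with at least $2\nu k$ usable edges to $A$, and suppose that $|A'|<|A|+\nu k$. For $T=A\cup((B\cap Y)\sm A')$ we have $\sigma\ge\tau k$, $d>-\nu k$ and $z^++a^+\le K\nu k/\theta$. By \eqref{eq:bal},
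\[
z^++z^-+a^+\le K\theta^4k+K\delta\sigma<\lambda_2\sigma ,
\]
which contradicts Lemma~\ref{lem:cut}. So the digraph is a robust $(\nu,\tau)$-outexpander, and the claim holds.

After the ordinary blocks we have disjoint paths that cover $X\cup Y$, whose ends are the vertices of the final blocks. If there are two pieces, consider the final block of $H_2$. Pair the two ends of each path that has both ends there, and pair the remaining vertices of the block arbitrarily across its parts. At least one pair is of the second kind, by our choice of outcome. So the matching given by the claim closes no cycle with our paths, and we add it. Now all paths have both ends in the final block of $H_1$. Apply the claim to this block, pairing the two ends of each path. The result is a single cycle, and its edges outside $J$ are rainbow, as noted in Section~\ref{sec:process}.\qed

\section{A technical lemma}

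In the two extremal cases we must fix a few edges before rounding. Their colours are then lost, which may be fatal for a vertex that sees only four colours. The lemma in this section deals with this.

Throughout the section, $1/n\ll\gamma\ll1$, all implied constants are absolute, and $G$ is a graph on $n$ vertices with a $b$-bounded colouring, where $n/8\le b\le0.126n$. We are given a partition $V(G)=A\cup B\cup Z$ with $A,B\ne\emptyset$. We are also given a graph $H$ with minimum degree at least $(1/2-\gamma)n$, which is either $G[A,B]$ (the \emph{bipartite case}) or $G[A]\cup G[B]$ (the \emph{clique case}). Thus $|Z|\le2\gamma n$, and $H$ has maximum degree at most $(1/2+\gamma)n$.

A \emph{$Z$-star} is a star of $G$ with its centre in $Z$ and its leaves outside $Z$. We regard linear forests as spanning, with isolated vertices counted as paths. A linear forest $F$ is \emph{balanced} if every vertex of $Z$ has degree two in $F$ and
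\begin{itemize}
\item[-] in the bipartite case, $\sum_{v\in A}(2-d_F(v))=\sum_{v\in B}(2-d_F(v))$;
\item[-] in the clique case, exactly two paths of $F$ have one end in $A$ and the other in $B$.
\end{itemize}

\begin{lemma}\label{lem:tech}
Let $\cR$ be a family of \emph{required} $Z$-stars, each with at least $0.145n$ edges. Let $\cO$ be a family of \emph{optional} $Z$-stars, each with between $n/5000$ and $0.076n$ edges, and let $e(\cO)$ be their total number of edges. Let $\Gamma\subseteq G$ have maximum degree at most $n/1000$. Suppose that $H$, $\Gamma$ and all these stars are pairwise edge-disjoint. Let $D$ be an integer with $0\le D\le\gamma n$ and
\begin{equation}\label{eq:supply}
\frac{e(\Gamma)}b+\frac{e(\cO)}{0.225n}>D-1 .
\end{equation}
Then there is a rainbow graph $F_0$, consisting of one edge from each required star and $D$ \emph{further edges} from $\Gamma$ and the optional stars, such that
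\begin{enumerate}[label=(\roman*)]
\item the edges taken from $\Gamma$ form a matching, and at most one edge is taken from each optional star;
\item the leaf of every edge taken from a star has degree one in $F_0$;
\item every balanced linear forest $F\subseteq F_0$ lies in a rainbow Hamilton cycle of $G$.
\end{enumerate}
\end{lemma}

We first show how to enlarge a set of colours so that losing them overloads no other colour. Let $d_c(v)$ be the number of edges of $H$ of colour $c$ at $v$. For a set $C$ of colours put $t_v=\frac2n\sum_{c\in C}d_c(v)$. Let $\phi(t)=t/(1-t)$ for $0\le t\le0.6$, and $\phi(t)=1.5$ for $t\ge0.6$.

\begin{lemma}\label{lem:closure}
Every set $C_0$ of $O(\gamma)n$ colours is contained in a set $C$ with $|C|\le40|C_0|$ such that
\[
\sum_v\phi(t_v)d_c(v)\le0.12n\qquad\text{for every colour }c\notin C.
\]
\end{lemma}
\begin{proof}
Starting from $C_0$, add colours that violate the inequality, one at a time. Let $\psi(t)=\int_0^t\phi$ and $\Psi=\sum_v\psi(t_v)$. As $\psi$ is convex, each addition increases $\Psi$ by at least $0.24$.

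Suppose that $|C|\le40|C_0|+1$. Since $\psi(1)=\log2.5<0.917$ and $t_v\le1+2\gamma$, we have $\psi(t_v)\le0.92t_v$. Also $\psi(t)\le t^2$ for $t\le1/2$, and $\sum_vt_v\le4b|C|/n\le0.504|C|$. So the set $V_1=\{v:t_v\ge0.001\}$ has size at most $504|C|$, and
\[
\sum_{v\in V_1}t_v\le\frac2n\big(b|C|+|V_1|^2\big)\le0.253|C| .
\]
Hence $0.24(|C|-|C_0|)\le\Psi\le(0.92\cdot0.253+0.001\cdot0.504)|C|\le0.234|C|$. This gives $|C|\le40|C_0|$, so the procedure ends before that size is exceeded.
\end{proof}

We also use a theorem of Haxell~\cite{Hax}. If a graph has maximum degree at most $\Delta$ and its vertices are partitioned into non-empty classes of size at least $2\Delta$, then some independent set meets every class.

\begin{proof}[Proof of Lemma~\ref{lem:tech}]
We split the proof into five steps.

\medskip\noindent\underline{A matching in $\Gamma$:}
Give an edge of $\Gamma$ of colour $c$ the \emph{value} $1-k_c/(0.14n)$, where $k_c$ is the number of edges of colour $c$ outside $\Gamma$. If $\Gamma$ has at least $k$ edges of colour $c$, this value is at least
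\[
1-0.9(b-k)/b=k/b+0.1(1-k/b)\ge0.1 .
\]
As long as some colour has $k$ remaining edges in $\Gamma$ with $1\le k\le b/2$, pick one of them, and delete that colour and all edges that meet the picked edge. At most $k+n/500$ edges are deleted, and the picked edge has value at least $k/b+0.05\ge(k+n/500)/b$. Afterwards every remaining colour has more than $b/2$ edges. By Haxell's theorem for the line graph, we can pick disjoint edges, one of each remaining colour.

The picked edges form a rainbow matching of total value at least $e(\Gamma)/b$. Keep at most $10D$ of them, forming a matching $M_0$ of total value $\omega\ge\min\{D,e(\Gamma)/b\}$.

\medskip\noindent\underline{The demands:}
Fill $D$ \emph{groups} in turn with optional stars, closing a group as soon as it has at least $0.145n$ edges. A closed group has fewer than $0.225n$ edges. Some groups may be left unfinished or empty, and some stars may be unused. The groups and the required stars are called \emph{demands}. A demand $i$ with edge set $E_i$ has \emph{size} $s_i=\min\{1,|E_i|/(0.145n)\}$. If $D>0$, then by \eqref{eq:supply}
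\begin{equation}\label{eq:deficit}
\omega+\sum_{\text{groups }i}s_i>D-1 .
\end{equation}

There are $O(\gamma)n$ demands. For each in turn, greedily choose up to ten \emph{private} edges from $E_i$. We require that the private edges have distinct colours and distinct leaves, and that they avoid the colours and vertices of $M_0$. Let $C_0$ be the set of colours of $M_0$ and of the private edges. Let $Z'$ consist of $V(M_0)$ and the leaves of the private edges. Both sets have size $O(\gamma)n$. If a demand has fewer than ten private edges, then all its edges with leaf outside $Z'$ have colours in $C_0$.

Take $C\supseteq C_0$ from Lemma~\ref{lem:closure} and put $U=\{v:t_v>0.6\}$. Then $|U|\le|C|=O(\gamma)n$. Each $u\in U$ is the centre of two edge-disjoint stars of $H$, each with at least $0.145n$ edges, with colours in $C$ and leaves outside $U$. Add these stars as new demands of size $1$, with no private edges.

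\medskip\noindent\underline{The options:}
If a demand $i$ has ten private edges, they are its \emph{options}, and each has value $s_i/10$. Otherwise its options are the edges of $E_i$ with leaf outside $Z'\cup U$. We call these \emph{floating} and give each the value $1/(0.14n)$. In addition, every edge of $M_0$ is an option of every group. All options have colours in $C$. We need two facts.

First, the options of any one colour have total value at most $1$. For a colour of $M_0$ this holds by the definition of value, as floating options lie outside $\Gamma$. Any other colour has value at most $0.9$ on floating options and at most $0.1$ on a private edge.

Second, the options of a demand $i$ outside $M_0$ have total value at least $s_i$, even if we discard the floating options whose leaves lie in some set of size $O(\gamma)n$. Indeed, every star has at least $n/5000$ edges and so loses at most one percent of them, and $0.99\cdot0.145>0.14$.

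\medskip\noindent\underline{Meeting every demand:}
Assign options to as many demands as possible, one to each, so that the colours are distinct and the floating options have distinct leaves. Suppose that a demand $i_0$ is left out. A \emph{chain} is a sequence of distinct demands $i_0,\dots,i_k$, with $k\ge0$, together with options $e_0,\dots,e_{k-1}$. Here $e_j$ is an option of $i_j$ and has the colour of the edge assigned to $i_{j+1}$. The floating options in a chain must have distinct leaves, none of which is used by the assignment. Let $I$ be the set of demands at which a chain ends, and fix one such chain for each $i\in I$.

Call an option $e$ of $i\in I$ \emph{live} unless it is floating and its leaf is used by the assignment or by the chain of $i$. If the colour of a live option $e$ were unused, then giving $e_0,\dots,e_{k-1},e$ to $i_0,\dots,i_k$ would enlarge the assignment. So the colour is held by a demand, which either lies on the chain or extends it. Hence all live options have colours held by $I\sm\{i_0\}$. By the first fact, their total value is at most $|I|-1$.

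By the second fact, their total value is at least $|I|$ if $I$ contains no group. If $I$ contains a group, it is at least $\omega+\sum_{i\in I}s_i$, which exceeds $|I|-1$ by \eqref{eq:deficit}. This contradiction shows that every demand is met. Let $F_0$ consist of the edges assigned to the required stars and the groups. Then (i) and (ii) hold.

\medskip\noindent\underline{Completing the cycle:}
Let $F\subseteq F_0$ be a balanced linear forest. Every $u\in U$ has degree at most one in $F$. Raise its degree to two with edges assigned to its two demands. Their leaves were isolated in $F$, so $F$ remains a balanced linear forest. It is rainbow, its colours lie in $C$, and no path ends in $Z\cup U$.

Orient the paths of $F$. In the clique case, orient the two paths between $A$ and $B$ in opposite directions. Let $X$ contain a copy $u^+$ of the last vertex $u$ of each path, and let $Y$ contain a copy $v^-$ of the first vertex $v$ of each path. Let $J$ pair the two ends of each path. Form a bipartite graph $H^*$ by joining $u^+$ to $v^-$ whenever $uv\in E(H)$ and $c(uv)\notin C$. Give this edge the colour of $uv$ and the weight
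\[
x_{u^+v^-}=\tfrac2n\big(1+\max\{\phi(t_u),\phi(t_v)\}\big)\in[2/n,5/n].
\]
The graph $H^*$ splits into two pieces. They join $A^+$ to $B^-$ and $B^+$ to $A^-$ in the bipartite case, and $A^+$ to $A^-$ and $B^+$ to $B^-$ in the clique case. Since $F$ is balanced, each piece has equally many vertices in $X$ and in $Y$, namely $(1/2\pm O(\gamma))n$. Some pair of $J$ meets both pieces: any isolated vertex of $F$ gives one in the bipartite case, and a path between $A$ and $B$ gives one in the clique case.

A copy of $u$ has $(1-t_u\pm O(\gamma))n/2$ neighbours in $H^*$. Since $1+\phi(t_u)=1/(1-t_u)$ and $\sum_v\phi(t_v)=O(\gamma)n$, its weight is $1\pm O(\gamma)$. This gives \ref{W1}.

Each piece has minimum degree at least $0.19n$ and misses $O(\gamma)n^2$ edges between its parts. Consider a set $S$ of at most half the vertices of a piece. If $|S|\le0.1n$, the minimum degree gives $|\partial S|\ge0.09n|S|$. Otherwise the same bound holds because the complete bipartite graph would have at least $(1/4-O(\gamma))n|S|$ such edges. This gives \ref{W2} with $\lambda=0.1$.

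Finally, by Lemma~\ref{lem:closure}, every colour has weight at most $\frac4n(b+0.12n)\le0.984$. So Theorem~\ref{thm:round} applies with $\eps=0.01$ and $L=5$. The matching it gives uses no colour of $C$, and it joins the paths of $F$ into a rainbow Hamilton cycle.
\end{proof}

In the next two sections we apply Lemma~\ref{lem:tech} with $A=A_0\sm Z$ and $B=B_0\sm Z$. Here $A_0,B_0$ come from the definition of closeness, and $Z$ is a set of $O(\gamma)n$ vertices containing all those outside $A_0\cup B_0$. The role of $\gamma$ in the lemma is played by a constant multiple of $\gamma$. We put $b=b(n)-1$, so that $n/8\le b\le0.126n$.

\section{Graphs which are close to \texorpdfstring{$2K_{n/2}$}{two cliques}}

\begin{theorem}\label{thm:cliques}
Suppose $1/n\ll\gamma\ll1$. If a Dirac graph $G$ on $n$ vertices is $\gamma$-close to $2K_{n/2}$, then every $b$-bounded colouring of $G$ contains a rainbow Hamilton cycle.
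\end{theorem}
\begin{proof}
Call a vertex \emph{mixed} if it has at least $0.15n$ neighbours in each of $A_0$ and $B_0$. Let $W$ consist of two mixed vertices, or of all of them if there are fewer than two. Put $D=2-|W|$. The set $Z$ will contain $W$, and each vertex of $W$ gets one required star into $A$ and one into $B$.

Suppose that $D=0$. Let $Z$ consist of $W$ and the vertices outside $A_0\cup B_0$. Give each vertex of $Z\sm W$ three required stars, and let $\cO$ and $\Gamma$ be empty. From the graph $F_0$ of Lemma~\ref{lem:tech}, keep both edges at each vertex of $W$. At each other vertex of $Z$, keep two edges that both go to $A$ or both go to $B$. This is a balanced linear forest, so we are done.

Suppose that $D>0$. Each vertex outside $W$ has fewer than $0.15n$ neighbours in one of $A_0,B_0$, and at least $0.3n$ in the other. Partition $V(G)\sm W$ into $A_1\supseteq A_0\sm W$ and $B_1\supseteq B_0\sm W$ according to where a vertex has more neighbours. We may assume that $|A_1|\le|B_1|$. Each vertex of $A_1$ has at least $n/2-(|A_1|-1)-|W|\ge1-|W|/2>0$ neighbours in $B_1$. So $G^*=G[A_1,B_1]$ has at least $0.49n$ edges. Its maximum degree is at most $(0.15+2\gamma)n$.

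Call a vertex \emph{high} if its degree in $G^*$ exceeds $n/1000$. Let $Z_1$ consist of $1000$ high vertices, or of all of them if there are fewer. Let $Z$ consist of $W$, $Z_1$ and the vertices outside $A_0\cup B_0$. Give each $v\in Z_1$ an optional star of $\lceil d_{G^*}(v)/2\rceil$ edges of $G^*$. Let $\Gamma$ consist of the edges of $G^*$ with no high end. Give each vertex of $Z\cap A_1$ two required stars into $A$, and each vertex of $Z\cap B_1$ two required stars into $B$.

If $Z_1$ contains all high vertices, then $e(\Gamma)+2e(\cO)\ge0.49n$. Otherwise $e(\cO)\ge n/2$. In both cases the left side of \eqref{eq:supply} exceeds $1$, so Lemma~\ref{lem:tech} applies. The $D$ further edges are disjoint edges of $G^*$. Keep them and both edges at each vertex of $W$. At each other vertex of $Z$, keep enough edges from its required stars to reach degree two. We obtain a linear forest with exactly $D+|W|=2$ paths between $A$ and $B$. It is balanced, and so lies in a rainbow Hamilton cycle.
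\end{proof}

\section{Graphs which are close to \texorpdfstring{$K_{n/2,n/2}$}{a complete bipartite graph}}

This is the only case in which the exact value of $b(n)$ matters.

\begin{theorem}\label{thm:bip}
Suppose $1/n\ll\gamma\ll1$. If a Dirac graph $G$ on $n$ vertices is $\gamma$-close to $K_{n/2,n/2}$, then every $b$-bounded colouring of $G$ contains a rainbow Hamilton cycle.
\end{theorem}
\begin{proof}
\underline{The partition:}
We partition $V(G)$ into sets $A_1,B_1,W$. A vertex is allowed in $A_1$ if it has at least $0.3n$ neighbours in $B_0$, in $B_1$ if it has at least $0.3n$ neighbours in $A_0$, and in $W$ if it has at least $0.15n$ neighbours in each. Every vertex is allowed somewhere. Start from an allowed partition with $A_0\subseteq A_1$ and $B_0\subseteq B_1$. By symmetry, we may assume that $D=|B_1|-|A_1|\ge0$.

While $D>0$, move a vertex from $B_1$ to $W$, or from $W$ to $A_1$, if such a move is allowed. Each move lowers $D$ by one, so there are $O(\gamma)n$ moves. If $D>0$ at the end, then the vertices of $B_1$ have fewer than $0.15n$ neighbours in $B_0$, and those of $W$ have fewer than $0.3n$.

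Put $B^*=B_1\cup W$ and $d=|B^*|-|A_1|=D+|W|$. Then $d=O(\gamma)n$, $d\equiv n\pmod2$ and $|B^*|=(n+d)/2$. For $v\in B^*$, let $d^*(v)$ be its degree in $G[B^*]$. We have $d^*(v)\ge k$, where $k=\lceil n/2\rceil-|A_1|=\lceil d/2\rceil$. Call $v\in B^*$ \emph{high} if $d^*(v)>n/1000$. All vertices of $W$ are high.

\medskip\noindent\underline{The stars:}
Let $Z_1$ consist of $500D$ high vertices of $B_1$, or of all of them if there are fewer. Let $Z$ consist of $Z_1$, the vertices that were moved, and the vertices outside $A_0\cup B_0$. Then $W\subseteq Z$, $A\subseteq A_1$ and $B\subseteq B_1$. Give each vertex of $Z\cap A_1$ two required stars into $B$, and each vertex of $Z\cap B_1$ two required stars into $A$. Give each vertex of $W$ one required star into $A$ and one into $B$. All these stars are taken to have $\lceil0.145n\rceil$ edges.

If $D=0$, let $\cO$ and $\Gamma$ be empty, so that \eqref{eq:supply} holds. Now suppose that $D>0$. Let $\Gamma$ be the subgraph induced by the vertices of $B^*$ that are not high. For $v\in Z_1$, split the edges from $v$ to $B$ as evenly as possible into two optional stars. For $v\in W$ with $d^*(v)\ge0.24n$, take one optional star of $\lceil0.07n\rceil$ new edges into $B$.

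\medskip\noindent\underline{The count:}
We verify \eqref{eq:supply} for $D>0$. Each $v\in Z_1$ has at least $d^*(v)-O(\gamma)n\ge0.0009n$ edges in its optional stars. So \eqref{eq:supply} holds if $|Z_1|=500D$. Otherwise the high vertices are exactly those of $Z_1\cup W$. Let $o(v)$ be the number of edges in the optional stars at $v$. As $2b\ge n/4$ and $k=O(\gamma)n$, every high vertex $v$ satisfies
\begin{equation}\label{eq:high}
\one[v\in W]+\frac{o(v)}{0.225n}\ge\frac{d^*(v)+k}{2b}.
\end{equation}
Indeed, for $v\in Z_1$ this follows from $o(v)\ge d^*(v)-O(\gamma)n$ and $d^*(v)>n/1000$. For $v\in W$ with $d^*(v)<0.24n$ the right side is less than $1$. For the other $v\in W$ it is at most $1.2+O(\gamma)$, while the left side exceeds $1.3$.

Summing the degrees in $G[B^*]$ of the vertices that are not high gives
\[
e(\Gamma)+\sum_{v\text{ high}}\frac{d^*(v)+k}2\ge\frac{k|B^*|}2=\frac{\lceil d/2\rceil(n+d)}4>(d-1)b .
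\]
The last inequality is trivial for $d=1$, and for $d\ge2$ it holds because $b<b(n)$. Dividing by $b$ and using \eqref{eq:high}, we get $e(\Gamma)/b+e(\cO)/(0.225n)+|W|>d-1$. This is \eqref{eq:supply}.

\medskip\noindent\underline{The forest:}
Take $F_0$ from Lemma~\ref{lem:tech}. Keep the $D$ further edges and, for each vertex of $W$, the edge from its required star into $B$. So far every vertex has degree at most two, and the vertices of $W$ have degree at least one. Add edges from the other required stars until every vertex of $Z$ has degree two. By (i) and (ii), the result is a linear forest $F$. It has no edge inside $A_1$ and exactly $D+|W|=|B^*|-|A_1|$ edges inside $B^*$. Therefore
\[
\sum_{v\in A_1}(2-d_F(v))=\sum_{v\in B^*}(2-d_F(v)).
\]
The vertices of $Z$ contribute nothing to either side. So $F$ is balanced, and it lies in a rainbow Hamilton cycle.
\end{proof}

\section{Expanders}

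In the remaining cases we apply Theorem~\ref{thm:round} directly, through the following criterion.

\begin{lemma}\label{lem:flow}
Suppose $1/n\ll\lambda,\eps\le1$ and $1\le\kappa\le5$. Let $G$ be a graph on $n$ vertices such that, for all $S,T\subseteq V(G)$,
\begin{equation}\label{eq:flow}
\frac\kappa n\,e(S,T)+n-|S|-|T|\ge\lambda\sigma,\qquad\text{where }\sigma=n-\big||S|-|T|\big| .
\end{equation}
Then every $(1-\eps)\frac n{2\kappa}$-bounded colouring of $G$ contains a rainbow Hamilton cycle.
\end{lemma}
\begin{proof}
Let $H$ have vertices $v^+$ and $v^-$ for $v\in V=V(G)$, and an edge $u^+v^-$ of colour $c(uv)$ for each ordered pair of adjacent vertices. Let $J$ pair $v^+$ with $v^-$. By Hoffman's circulation theorem, $H$ has a fractional perfect matching $x$ with all weights in $[\lambda/n,\kappa/n]$ provided that
\[
\frac\kappa n\,e(S,T)-\frac\lambda n\,e(V\sm S,V\sm T)\ge|S|+|T|-n\qquad\text{for all }S,T.
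\]
This follows from \eqref{eq:flow}, since $e(V\sm S,V\sm T)\le n\sigma$. Properties \ref{W1} and \ref{W3} are immediate.

For \ref{W2}, write $U=S^+\cup(V\sm T)^-$, so that $\min\{|U|,2n-|U|\}=\sigma$. Replacing $U$ by its complement if necessary, we may assume that $|S|+|T|\ge n$. Then \eqref{eq:flow} gives $x(\partial U)\ge\lambda e(S,T)/n\ge\lambda^2\sigma/5$. Now apply Theorem~\ref{thm:round} with one piece.
\end{proof}

To check \eqref{eq:flow} we may assume that $|S|\ge|T|$. Put $u=1-|S|/n$ and $t=|T|/n$, so that $0\le t\le1-u$ and $\sigma=(u+t)n$. If $G$ has minimum degree at least $\alpha n$, then $e(S,T)\ge t(\alpha-u)_+n^2$. So the left side of \eqref{eq:flow} is at least $n\,\Theta_{\kappa,\alpha}(u,t)$, where
\[
\Theta_{\kappa,\alpha}(u,t)=\kappa t(\alpha-u)_++u-t .
\]

\begin{theorem}\label{thm:mix}
Suppose $1/n\ll\eps\ll\nu\ll1$. Every $(1/8+\eps)n$-bounded colouring of a $\nu$-mixing Dirac graph on $n$ vertices contains a rainbow Hamilton cycle.
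\end{theorem}
\begin{proof}
Choose $\eps\ll\lambda\ll\nu$. We first prove \eqref{eq:flow} with $\kappa=4$ and with $2\lambda$ in place of $\lambda$. Write $\Theta=\Theta_{4,1/2}$.

If $u\le1/8$, then $\Theta=t(1-4u)+u\ge(u+t)/2$. If $1/8\le u<1/2$, then $\Theta$ is affine in $t$, with values $u$ at $t=0$ and $(1-2u)^2$ at $t=1-u$. If $u\ge1/2$, then $\Theta=u-t\ge2u-1$. So, for $u\ge1/8$, the function $\Theta$ is positive except at $u=t=1/2$. By compactness, it is at least $2\lambda$ there unless $u,t=1/2\pm\nu$. In that last case $e(S,T)\ge\nu n^2$, so the left side of \eqref{eq:flow} is at least $4\nu n-2\nu n\ge2\lambda\sigma$.

Since $e(S,T)\le n\sigma$, it follows that \eqref{eq:flow} holds with $\kappa=4-\lambda$. As $1/8+\eps\le(1-\eps)/(8-2\lambda)$, Lemma~\ref{lem:flow} completes the proof.
\end{proof}

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:sharp} and~\ref{thm:alpha} and Corollary~\ref{cor}}

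\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $1/n\ll\eps\ll\nu\ll\gamma\ll1$, so that $b(n)\le(1/8+\eps)n$. By Lemma~\ref{lem:tri}, one of Theorems~\ref{thm:cliques}, \ref{thm:bip} and~\ref{thm:mix} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We use the construction of~\cite{CP}. Let $d$ attain the minimum in the definition of $b(n)$. Take an independent set $A$ of size $(n-d)/2$ and join it completely to a set $B$ of size $(n+d)/2$. On $B$ place a graph with minimum degree at least $k=\lceil d/2\rceil$ and with $\lceil k|B|/2\rceil$ edges. The result is a Dirac graph. Colour the edges inside $B$ as evenly as possible with $d-1$ colours, and give every other edge its own colour. This colouring is $b(n)$-bounded. Every Hamilton cycle has exactly $d$ edges inside $B$, so none is rainbow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alpha}]
For $a>0$, the AM--GM inequality gives
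\begin{equation}\label{eq:amgm}
\frac{(1/2+a)(\alpha-1/2+a)}{4a}=\frac14\Big(\alpha+a+\frac{\alpha-1/2}{2a}\Big)\ge\mu(\alpha),
\end{equation}
with equality at $a=\frac12\sqrt{2\alpha-1}$.

Let $\kappa_0=1/(2\mu(\alpha))\in(1,4)$. We claim that $\Theta_{\kappa_0,\alpha}(u,t)\ge(u-t)_+$ for $0\le t\le1-u$. It is enough to show that $\Theta_{\kappa_0,\alpha}\ge0$, and this is clear for $u\ge1/2$. For $u<1/2$ the function is affine in $t$. It is non-negative at $t=0$, and also at $t=1-u$ by \eqref{eq:amgm} with $a=1/2-u$.

Choose $\lambda\ll\xi\ll\eps,\alpha-1/2$ and put $\kappa=\kappa_0+\xi$. Then
\[
\Theta_{\kappa,\alpha}(u,t)\ge\xi t(\alpha-u)_++(u-t)_+\ge\lambda(u+t).
\]
For the last step, if $u\le(\alpha+1/2)/2$, use $u+t\le2t+(u-t)_+$. Otherwise use $u-t\ge2u-1\ge\alpha-1/2$. So \eqref{eq:flow} holds. As $\mu(\alpha)-\eps\le(1-\xi)/(2\kappa)$, Lemma~\ref{lem:flow} gives the first assertion.

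For the second, let $a=\frac12\sqrt{2\alpha-1}$, so that $\alpha-1/2<a<1/2$. Repeat the construction in the proof of Theorem~\ref{thm:sharp} with $|B|=\lceil(1/2+a)n\rceil$, $k=\lceil\alpha n\rceil-|A|$ and $d=|B|-|A|$. The graph has minimum degree at least $\alpha n$ and no rainbow Hamilton cycle. By the case of equality in \eqref{eq:amgm}, its colouring is $(\mu(\alpha)+o(1))n$-bounded.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The first assertion follows from Theorem~\ref{thm:alpha}, since $\mu(\alpha)\to1/2$ as $\alpha\to1$. For the second, view the array as a colouring of $K_{n,n}$ and give every edge weight $1/n$. Theorem~\ref{thm:round} applies with one piece, $L=1$, $\lambda=1/2$ and any $J$. The rainbow perfect matching it gives is a transversal.
\end{proof}

\end{document}
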